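# LIFTING PROBLEMS, THE HASSE PRINCIPLE, AND HILBERT'S TENTH PROBLEM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Fix a fibration over a finite complex, with simply connected fibre of finite type, and ask which maps from $d$-dimensional complexes to the base can be lifted. We classify the fibrations for which a single obstruction class gives the answer, and those for which the answer can be found one prime at a time. For the first kind the problem is solvable in polynomial time, and for the rest of the second kind it is NP-complete. Every other lifting problem is at least as hard as Hilbert's tenth problem over some number field. Conversely, Hilbert's tenth problem over any number field is equivalent to a lifting problem. Deciding whether a free involution admits an equivariant map to the antipodal $2$-sphere is at least as hard as deciding whether a variety has a rational point. With the recently announced unsolvability of the latter problem, it follows that the Borsuk–Ulam index is not computable.

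## 1. Introduction

Questions about vector fields, reductions of structure groups and equivariant maps all have the same form. One is given a diagram

$$\begin{array}{ccc} & & E\\ & & \downarrow p\\ B & \xrightarrow{\ g\ } & Y\end{array}$$

in which the fibration $p$ is fixed and $g$ varies, and one wants to know whether $g$ lifts to $E$. For which $p$ does this question have a usable answer?

The best possible answer is a single obstruction class. Christensen, Dwyer and Isaksen [8] determined when such a class exists for extension-lifting problems in a pointed proper model category. In the dual form of their theorem, $p$ must be a retract of a principal fibration. For other fibrations one can try to work one prime at a time, or at least hope for an algorithm, as Steenrod did for extension problems [23]. This paper determines how far these approaches can go.

We assume that $Y$ is a finite complex, with any fundamental group, and that the fibre is simply connected and of finite type. We bound the dimension of $B$ by an arbitrary integer $d$. Let $P\to Y$ be the fibrewise $(d-1)$st Postnikov section of $p$, and let $P_{\mathbb Q}$ be its fibrewise rationalization. To allow twisted coefficients, we call a fibration *principal* if it consists of the vertical paths between two sections of another fibration.

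We prove two classification results (Theorem 8.1). First, $p$ has an obstruction theory if and only if some self-map of $P$ over $Y$ factors through a principal fibration. Second, say that $p$ satisfies the *Hasse principle* if $g$ lifts whenever it lifts after fibrewise completion at each prime. This happens if and only if some self-map of $P$, followed by $P\to P_{\mathbb Q}$, factors through a principal fibration. The corresponding principle for homotopy of maps always holds, by Sullivan [24]. Ours concerns existence.

These two properties govern the difficulty of the lifting problem (Theorem 8.2).

1. If $p$ has an obstruction theory, the problem is solvable in polynomial time.
2. If $p$ satisfies the Hasse principle but has no obstruction theory, the problem is NP-complete.
3. If the Hasse principle fails, the problem is at least as hard as Hilbert's tenth problem over some number field.

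Fields appear here, rather than rings of integers, because there is no boundary condition. A lift can be composed with any self-map of $P$, and non-invertible self-maps clear denominators. In fact Hilbert's tenth problem over each number field is *equivalent* to a lifting problem (Theorem 9.2). Thus all problems of the third kind are undecidable if and only if Hilbert's tenth problem is unsolvable over every number field. We do not settle that question of number theory. For $\mathbb Q$, unsolvability is the theorem of the recent preprint [19]. We use it only to pass from "at least as hard as Hilbert's tenth problem over $\mathbb Q$" to "undecidable".

The field is $\mathbb Q$ when the fibre is an even-dimensional sphere. As a result we can determine, for all $n\ge 2$ and all $d$, the difficulty of deciding whether a $d$-complex with a free involution maps equivariantly to $S^n$ (Theorem 9.4).

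Algorithms in this subject begin with Brown [4]. Čadek, Krčál and Vokřínek [7] solved lifting-extension problems in the stable range in polynomial time. Outside that range, extension of maps to even spheres is undecidable [6]. Vokřínek [26] proved decidability when the unstable homotopy groups of the fibre are finite. This narrows the Borsuk–Ulam index down to two values. The closest work is that of Manin [17], who showed that extension of maps to a rational H-space is decidable and related the other targets to Diophantine equations. He left the fibrewise problem open, and showed by an example that its decidability is not guaranteed by an H-space structure on the fibre. Our first case is related to the algorithm for homotopy of maps in [11].

Several tools come from elsewhere. Cores and operations are used as in the theory of constraint satisfaction [2] [5] [28], and the study of operations on spaces through homotopy groups goes back to Taylor [25]. Lemma 3.3 is the algebraic part of a theorem of Sipacheva [22]. The periodicity in Section 5 has predecessors in [17] and [26]. Lemma 6.3 uses the ring of scalars of a bilinear map as in [12].

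The paper is arranged as follows. Section 2 fixes conventions, and Section 3 treats obstruction theories. Section 4 turns lifting problems for principal fibrations into equations in nilpotent groups. Sections 5 and 6 prove the two halves of the criterion for the Hasse principle, and Section 7 proves NP-hardness. The classification is assembled in Section 8, and Section 9 contains the applications.

We use standard facts about diagrams, localization and completion from [3] and [14], and about nilpotent groups from [13].

## 2. Fibrations and Diagrams

Throughout, $Y$ is a finite connected simplicial complex, $d\geq 2$, and $p:E\to Y$ is a fibration whose fibre $F$ is simply connected with finitely generated homotopy groups. Maps between spaces over $Y$ are maps over $Y$. We write $X^k$ for the $k$-fold fibre product, $\operatorname{Map}_Y(B,X)$ for the derived mapping space, and $[B,X]$ for its set of components. Maps, limits and colimits of spaces are meant in the homotopical sense unless they are called strict. Reductions are many-one and run in polynomial time.

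**Definition 2.1.** An instance of $\operatorname{Lift}(p,d)$ is a finite simplicial complex $B$ of dimension at most $d$ with a simplicial map $g:B\to Y$. The question is whether $g$ has a continuous lift to $E$.

For a number field $\mathbb K$, an instance of $\operatorname{H10}(\mathbb K)$ is a finite system of equations of the forms $x=1$, $x+y=z$ and $xy=z$. The question is whether it has a solution in $\mathbb K$.

Since $p$ is fixed, an algorithm may contain any finite amount of information about it. The problem $\operatorname{H10}(\mathbb K)$ is Hilbert's tenth problem over $\mathbb K$, because coefficients in $\mathbb K$ can be eliminated by adding an unknown root of the minimal polynomial of a primitive element.

A space has *finite type* if it is equivalent to a CW complex with finite skeleta. It is *$\pi$-finite* if it has finitely many components and finitely many non-zero homotopy groups, all finite. Such spaces have finite type, as do connected nilpotent spaces with finitely generated homotopy groups. If the base and fibre of a fibration have finite type, so does the total space.

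A *diagram* is a functor from the poset of simplices of $Y$ to simplicial sets. Its Bousfield–Kan homotopy colimit, denoted by $h$, is a space over $Y$. The right adjoint of $h$ sends a fibration $X$ to the diagram $\sigma\mapsto\operatorname{Sing}(X|_\sigma)$. It identifies fibrations with the diagrams all of whose maps are weak equivalences, and we use the same letter for both. In this way homotopy functors can be applied fibrewise.

For a simplicial map $g:B\to Y$, let $\mathbf B(\sigma)$ be the barycentric subdivision of $g^{-1}(\sigma)$. The diagram $\mathbf B$ is projectively cofibrant, with one cell for each simplex of the subdivision of $B$, and $h\mathbf B\simeq B$. So lifts of $g$ to $X$ correspond to maps $\mathbf B\to X$.

Call a fibration *truncated* if the homotopy groups of its fibre vanish in degrees $\geq d$. Connectivity of maps of diagrams is defined objectwise. We use two standard facts about a $d$-connected map $X\to X'$ of diagrams or of spaces over $Y$.

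**(T1)** If $\dim B\leq d$, every map from $\mathbf B$ (or $B$) to $X'$ lifts to $X$.

**(T2)** The map induces an equivalence on spaces of maps into any truncated fibration.

Let $P$ be the truncation of $E$, and let $\pi=\bigoplus_{i<d}\pi_iF$. A complex of any dimension lifts to $P$ if and only if its $d$-skeleton lifts to $E$. In reductions we may therefore build complexes of any bounded dimension and ask whether they lift to $P$.

Write $\hat X$ for the product of the $\ell$-completions of $X$ over all primes $\ell$, formed fibrewise for fibrations. The fibre of $\hat P$ has homotopy $\hat\pi=\pi\otimes\hat{\mathbb Z}$. We need the following facts [3] [24].

**(C1)** $\hat P$ is the limit of a tower of fibrations $Z_j$ with simply connected $\pi$-finite fibres. If $B$ has finite type, then $[B,\hat P]=\lim\,[B,Z_j]$ is an inverse limit of finite sets.

**(C2)** If $X$ is a simply connected space of finite type, the homotopy fibre of $X\to\hat X$ is connected and its homotopy groups are rational vector spaces. Hence $X\to\hat X$, and any colimit of such maps, has the unique left lifting property with respect to maps whose fibres have finite homotopy groups.

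**Lemma 2.2.** *Let $X\to Y$ be a fibration with $X$ of finite type. Let $L$ be a finite complex with a simplicial map to $Y$ and a lift to $X$. Then $L$ is a full subcomplex of a finite complex $L'$ to which these data extend, in such a way that $L'\to X$ is $d$-connected.*

*Proof.* Deform $L\to X$ into a finite skeleton of dimension at least $d$ of a CW model of $X$. Replace the mapping cylinder, relative to $L$, by a finite simplicial complex in which $L$ is full. Make the map to $Y$ simplicial by relative simplicial approximation [27], and lift the resulting homotopy to $X$. □

## 3. Obstruction Theories

**Definition 3.1.** A fibration over $Y$ is **principal** if it is equivalent to the space of vertical paths between two sections $s_0,s_1$ of a fibration $W\to Y$.

We say that $p$ **has an obstruction theory** in dimension $d$ if there are such $W,s_0,s_1$ with the following property: a map $g$ from a finite complex of dimension at most $d$ lifts to $E$ if and only if $s_1g=s_0g$ in $[B,W]$.

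We say that $p$ **satisfies the Hasse principle** in dimension $d$ if such a map lifts to $E$ whenever it lifts to $\hat E$, or equivalently to $\hat P$.

The class $s_1g$ is the obstruction, and $s_0g$ plays the role of zero. When $W$ is a product and $s_0$ is constant, this is the kind of obstruction considered in [8].

A diagram $X$ is *Mal'tsev* if the map $X^2\cup_XX^2\to X$ given by $(x,y,y)\mapsto x$ and $(y,y,x)\mapsto x$ extends over $X^3$. On an injectively fibrant model the extension can be chosen strict. Principal fibrations are Mal'tsev: model the paths by morphisms in the loop groupoid [10], and use $xy^{-1}z$.

For a fibration $X$, regard $Q=X^2$ as a fibration over $X$ with the diagonal section. Projection to the middle coordinate identifies the pair $(X^3,\,X^2\cup_XX^2)$ with $(Q\times_XQ,\,Q\vee_XQ)$. So $X$ is Mal'tsev exactly when $Q$ is a fibrewise H-space over $X$.

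If the fibre of $X$ is simply connected, a map $X^k\to X$ acts on its homotopy groups by $(x_i)\mapsto\sum a_ix_i$. We call $(a_1,\dots,a_k)$ the *coefficients* of the map.

**Lemma 3.2.** *If some map $f:X^3\to X$ has coefficients $(1,-1,1)$, then $X$ is Mal'tsev.*

*Proof.* The restriction of $f$ to the diagonal is an equivalence. After composing with its inverse, $f$ defines a fibrewise pointed map $Q\times_XQ\to Q$. This is an equivalence on each factor. Precompose with the inverses of these two equivalences. □

For a non-empty set $S$, let $T(S)$ be the set of elements $x_0x_1^{-1}x_2\cdots x_{2n}$ of the free group on $S$. It is a left torsor for the subgroup $G(S)$ generated by the elements $xy^{-1}$. For any $x_0\in S$, the group $G(S)$ is free on the elements $xx_0^{-1}$ with $x\neq x_0$.

**Lemma 3.3.** *A set $S$ with an operation $m$ satisfying $m(x,y,y)=x=m(y,y,x)$ has a retraction $r:T(S)\to S$ that is natural for maps preserving $m$.*

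*Proof.* For $x\in S^{2n+1}$, write $w(x)$ for the corresponding element of $T(S)$. Let $\partial_ix$ be obtained by deleting $x_i$ and $x_{i+1}$, and $\epsilon_ix$ by overwriting $x_{i+1}$ with $x_i$. We need natural maps $r_n:S^{2n+1}\to S$ with $r_0=\mathrm{id}$ and $r_n(x)=r_{n-1}(\partial_ix)$ whenever $x_i=x_{i+1}$.

Suppose that $r_0,\dots,r_{n-1}$ are given, so that $r$ is defined on elements of length less than $2n+1$. Put $u_{-1}(x)=x_0$ and
$$u_i(x)=m\big(u_{i-1}(x),\ u_{i-1}(\epsilon_ix),\ r_{n-1}(\partial_ix)\big),\qquad 0\leq i<2n.$$
We claim that $u_i(x)=r(w(x))$ if $x_j=x_{j+1}$ for some $j\leq i$. If $j=i$, the first two arguments of $m$ agree. If $j<i$, then $\epsilon_ix$ has the same repetition, so by induction the last two arguments agree and the first is $r(w(x))$. This proves the claim, and we take $r_n=u_{2n-1}$. □

Apply $T$ and $G$ degreewise to diagrams. By the lemma, *every map from a diagram $X$ to a Mal'tsev diagram extends over $T(X)$.* For a connected simplicial set $S$, both $T(S)$ and $G(S)$ are isomorphic to Milnor's model of $\Omega\Sigma S$ [18]. Hence if $X$ is a fibration with connected fibre, so is $T(X)$. It is principal, with $W=BG(X)$ and with sections classifying the torsors $G(X)$ and $T(X)$. Note that $T(P)$ has finite type.

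**Proposition 3.4.** *The following are equivalent:*

(a) *$p$ has an obstruction theory in dimension $d$;*

(b) *there is a map $T(P)\to P$;*

(c) *some self-map of $P$ factors through a principal fibration.*

*Proof.* The preceding remarks show that (b) and (c) are equivalent. If (c) holds, the same maps lift to $P$ and to the principal fibration, which gives (a).

Assume (a), and let $X$ be the truncation of the fibration of paths from $s_0$ to $s_1$. It is again principal. By (T1) and (T2), a space of finite type over $Y$ lifts to $X$ if and only if it lifts to $P$. Thus there is a map $P\to X$. It extends over $T(P)$, and so $T(P)$ lifts to $P$. □

*Remark* 3.5. If all self-maps of $P$ are equivalences, (c) says that $P$ is a retract of a principal fibration, as in [8]. If $F$ is $(n-1)$-connected and $d<2n$, then $P\to T(P)$ is $d$-connected by Freudenthal's theorem, so (b) holds.

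## 4. Nilpotent Models

We now replace $T(P)$ by a diagram in which one can compute.

Choose a diagram $K$ of finite simplicial sets with a $d$-connected map $K\to P$. This is done by induction on $\sigma$, using that $P(\sigma)$ is a Kan complex of finite type. By Curtis's theorem [9], the connectivity of the lower central terms $\gamma_c$ of a connected free simplicial group tends to infinity with $c$. Fix $c$ so large that
$$T(K)\longrightarrow N=\gamma_{c+1}G(K)\backslash T(K)$$
is $d$-connected. Then $N$ is a torsor for $G=G(K)/\gamma_{c+1}$, and each group $G(\sigma)_k$ is free nilpotent of finite rank.

Let $G^{(m)}\subset G$ be generated by the $m$th powers, and put $N_m=G^{(m)}\backslash N$. Each set $N_m(\sigma)_k$ is finite. The diagrams $N$ and $N_m$ are objectwise Kan, so every map from $\mathbf B$ to one of them has a strict representative.

**Proposition 4.1.** *Fix $m$. Let $\dim B\le d$, and let $t:\mathbf B\to N_m$ be a strict map.*

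(a) *One can decide in polynomial time whether $t$ lifts strictly to $N$.*

(b) *If $t$ lifts strictly to $N_{m'}$ for every multiple $m'$ of $m$, then it lifts strictly to $N$.*

*Proof.* For a $k$-simplex $s$ of the subdivision of $B$, let $\sigma_s$ be the smallest simplex of $Y$ containing its image. A strict map $\mathbf B\to N$ is a family $x_s\in N(\sigma_s)_k$ such that $d_ix_s$ is the image of $x_{d_is}$ for all $s$ and $i$.

Fix representatives in $N$ for the finitely many simplices of $N_m$ of dimension at most $d$. A lift of $t$ has the form $x_s=u_sa_s$, where $a_s$ represents $t(s)$ and $u_s\in G^{(m)}(\sigma_s)_k$. The conditions on $u=(u_s)$ amount to an equation
$$\lambda(u)\,b=\mu(u),\tag{4.1}$$
where $\lambda,\mu:U\to H$ are homomorphisms and $b\in H$. Here $U$ is the product of the groups containing the $u_s$, and $H$ has a factor $G(\sigma_s)_{k-1}$ for each pair $(s,i)$. The factors of $U$ and $H$ and the components of $\lambda,\mu,b$ come from fixed finite lists.

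Equation (4.1) is solvable if and only if $(b,1)$ lies in the product of two subgroups of $H\times H$, namely the image of $(\lambda,\mu)$ and the diagonal. A product of two subgroups of a polycyclic group is closed in the profinite topology [16]. This proves (b).

For (a), we solve (4.1) modulo $\gamma_jH$ for $j=1,\dots,c+1$. If there is a solution $v$ modulo $\gamma_jH$, then the set of solutions is $U_jv$, where $U_j$ is the subgroup on which $\lambda\equiv\mu$. Suppose that we know $v$ and generators $u_1,\dots,u_r$ of $U_j$. The formula $\theta(u)=\mu(u)^{-1}\lambda(u)$ defines a homomorphism $U_j\to\gamma_jH/\gamma_{j+1}H$, and $uv$ is a solution modulo $\gamma_{j+1}H$ exactly when
$$\theta(u)\cdot\mu(v)^{-1}\lambda(v)b\equiv1.$$
For $u=u_1^{n_1}\cdots u_r^{n_r}$ this is a linear system in the integers $n_i$. In polynomial time we find a solution, if there is one, and a basis of the homogeneous solutions [15]. The group $U_{j+1}=\ker\theta$ is generated by the elements corresponding to this basis, together with the iterated commutators of weights $2,\dots,c$ in the $u_i$. There are $O(r^c)$ of these generators.

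In Mal'cev coordinates, products, powers and homomorphisms for the groups on our list are given by fixed polynomials [13]. These groups embed in unitriangular matrix groups of fixed size, with entries and coordinates polynomial in each other. So the coordinates of a product of $r$ powers have length polynomial in $r$ and in the length of the data. Each step therefore takes polynomial time, and the number $c$ of steps is fixed. □

**Corollary 4.2.** *If $p$ has an obstruction theory in dimension $d$, then $\operatorname{Lift}(p,d)$ is solvable in polynomial time.*

*Proof.* By Proposition 3.4 and (T2), there are maps $K\to N\to P$. By (T1), $g$ lifts to $P$ if and only if there is a map $\mathbf B\to N$. Apply Proposition 4.1(a) with $m=1$. □

## 5. Fibrations that Satisfy the Hasse Principle

This section concerns the following condition.

**(R)** For some self-map $\phi$ of $P$, the composite $P\xrightarrow{\phi}P\to P_{\mathbb Q}$ factors through a principal fibration.

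We show that under (R), the lifting problem is equation (4.1) together with a congruence condition.

**Lemma 5.1.** *Every fibration over $hN$ with $\pi$-finite fibre is pulled back from some $hN_m$.*

*Proof.* Let $m$ run through the factorials, fix $\sigma$, and put $V_m=G^{(m)}(\sigma)$. This is a connected simplicial group with finitely generated homotopy groups.

Given $m,k,n$, the image of $\pi_kV_{m'}\to\pi_kV_m$ lies in $n\,\pi_kV_m$ for large $m'$. To see this, let $A$ be the group of Moore $k$-cycles of $V_m$. The subgroup generated by $n$th powers has finite index in $A$, and all subgroups of $G(\sigma)_k$ are closed in the profinite topology. So that subgroup contains $A\cap V_{m'}$ for large $m'$.

It follows that $\operatorname{colim}\tilde H^*(V_m;\mathbb F_\ell)=0$ for every prime $\ell$. Indeed, the Serre spectral sequences of the Postnikov towers reduce this to the towers $K(\pi_kV_m,k)$. Let $t$ be the order of the torsion subgroup of $\pi_kV_m$. A transition map with image in $\ell t\,\pi_kV_m$ factors through multiplication by $\ell$ on the free abelian group $t\,\pi_kV_m$. Multiplication by $\ell$ induces zero on $\tilde H^*(K(\mathbb Z^r,k);\mathbb F_\ell)$, which is generated in degree $k$ under products and Steenrod operations.

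Now let $\Theta$ be $\pi$-finite. A pointed map $V_m\to\Theta$ becomes trivial on $\pi_1$ as $m$ increases. It then lifts successively through the Whitehead tower of $\Theta$, and so it becomes null. Applying this to all loop spaces of $\Theta$ gives $\operatorname{colim}\operatorname{Map}(V_m,\Theta)\simeq\Theta$. The same holds for the cartesian powers of $V_m$.

The space $N_m(\sigma)$ is the realization of the bar construction $[n]\mapsto V_m^n\times N(\sigma)$. Since $\operatorname{Map}(N(\sigma),\Theta)$ is $\pi$-finite, we have
$$\operatorname{colim}_m\operatorname{Map}(V_m^n\times N(\sigma),\Theta)\simeq\operatorname{Map}(N(\sigma),\Theta)$$
for every $n$. Sequential colimits commute with totalizations of uniformly truncated spaces, and with limits over the finite poset of simplices of $Y$. Hence $\operatorname{colim}\operatorname{Map}(hN_m,\Theta)\simeq\operatorname{Map}(hN,\Theta)$. Take $\Theta$ to be the classifying space of the self-equivalences of the fibre. □

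**Lemma 5.2.** *If (R) holds, then $hK\to hN$ factors through a fibration $Z\to hN$ with $\pi$-finite fibre such that $Z$ lifts to $P$.*

*Proof.* The map $K\to P\xrightarrow{\phi}P\to P_{\mathbb Q}$ extends over $T(K)$, and hence over $N$. So $hK\to hN$ factors through $W=hN\times_{P_{\mathbb Q}}P$. The fibre of $W\to hN$ is connected. Its homotopy groups $M_k$ are abelian torsion groups, almost all zero, and their $n$-torsion subgroups $M_k[n]$ are finite.

Let $W_k$ be the Moore–Postnikov stages of $W\to hN$. We construct factorizations $hK\to W'_k\to W_k$ in which $W'_k\to hN$ has $\pi$-finite fibre, starting from $W_0'=hN$. The pullback of $W_k$ to $W'_{k-1}$, with its section over $hK$, is classified by an element of $H^{k+1}(W'_{k-1},hK;M_k)$, with local coefficients. Both spaces have finite type, so this element comes from a class with coefficients in some $M_k[n]$. That class defines $W_k'$ and the required maps. Let $Z$ be the last stage. □

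**Proposition 5.3.** *If (R) holds, then $p$ satisfies the Hasse principle in dimension $d$, and $\operatorname{Lift}(p,d)$ is in NP.*

*Proof.* By the two lemmas, $Z$ is pulled back from a fibration $\bar Z\to hN_m$. Call a map of diagrams $t:X\to N_m$ *admissible* if $ht$ lifts to $\bar Z$. The map $K\to N_m$ is admissible.

We claim that $g$ lifts to $P$ if and only if some admissible strict map $\mathbf B\to N_m$ lifts strictly to $N$. A lift of $g$ gives a map $\mathbf B\to K$ by (T1), and we compose it with $K\to N$. Conversely, a map $\mathbf B\to N$ with admissible reduction gives $B\simeq h\mathbf B\to Z\to P$.

Choose $\bar Z\to hN_m$ to be a minimal Kan fibration. Then $\bar Z$ is finite in each degree. The simplicial set $h\mathbf B$ has bounded dimension, and its size is linear in that of $B$. So a strict map $t:\mathbf B\to N_m$ together with a strict lift of $ht$ is a certificate of linear size. It can be checked in polynomial time by Proposition 4.1(a).

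Finally, suppose that $g$ lifts to $\hat P$. The map $\hat K\to\hat P$ is $d$-connected, so we get $\mathbf B\to\hat K$. By (C2), the maps $K\to N_{m'}$ extend uniquely over $\hat K$, and $\hat K\to N_m$ is admissible. Thus for each $j\ge m$ there is a strict map $\mathbf B\to N_{j!}$ with admissible reduction. There are only finitely many strict maps $\mathbf B\to N_m$, so one reduction occurs for infinitely many $j$. It lifts to $N$ by Proposition 4.1(b). □

## 6. Fibrations that Encode a Number Field

We next prove the converse. The first step is to isolate the part of $P_{\mathbb Q}$ that no self-map of $P$ can destroy.

**Lemma 6.1.** *There are a truncated fibration $C$ with simply connected rational fibre, maps $\rho:P_{\mathbb Q}\to C$ and $\iota:C\to P_{\mathbb Q}$, and a self-map $e$ of $P$, such that $e_{\mathbb Q}\simeq\iota\rho$ and $\rho\phi_{\mathbb Q}\iota$ is an equivalence for every self-map $\phi$ of $P$.*

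*Proof.* Choose a self-map $f$ of $P$ of least rank on $\pi\otimes\mathbb Q$, and use the same letter for its rationalization. All positive powers of $f$ have the same kernel and the same image on $\pi\otimes\mathbb Q$. Let $C$ be the telescope of $f$ on $P_{\mathbb Q}$, with structure maps $\rho=\rho_0,\rho_1,\dots$. On homotopy groups of fibres, $\rho$ is onto with kernel $\ker f$.

Let $X$ be $C$ or $P_{\mathbb Q}$. Its fibre is rationally equivalent to a space of finite type. Since $Y$ is finite and $P_{\mathbb Q}$ is truncated and fibrewise rational, $\operatorname{Map}_Y(X,-)$ commutes with this telescope. So $\mathrm{id}_C\simeq\rho_n\iota'$ for some $n$ and $\iota'$. The maps $\iota'\rho$ and $f^n$ agree after composition with $\rho_n$, so $f^k\iota'\rho\simeq f^{k+n}$ for some $k\geq1$. Put $\iota=f^k\iota'$ and $e=f^{k+n}$.

On homotopy groups, $\iota$ is injective with image $\operatorname{im}f$. By minimality, $f\phi f$ has the same rank as $f$. Hence $\rho\phi_{\mathbb Q}\iota$ is bijective on homotopy groups. □

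We call $C$ the *rational core* of $P$. If it is Mal'tsev, then $P\to C$ extends over $T(P)$, so (R) holds with $\phi=e$. Otherwise we shall find a non-abelian fundamental group.

**Proposition 6.2.** *If $C$ is not Mal'tsev, there is a finite complex $S$ over $Y$ with a lift $s:S\to P$ such that $\pi_1(\operatorname{Map}_Y(S,C),\rho s)$ is not abelian.*

*Proof.* Suppose that all these groups are abelian. We first remove the restrictions on $S$ and on the base point. Let $\mathcal L X$ be the fibrewise space of free maps from $S^1\vee S^1$ to $X$. A pair of loops at one point of $\operatorname{Map}_Y(S,C)$ is a map $S\to\mathcal LC$. The space $\mathcal LP$ has finite type, so the pair given by $\mathcal LP\to\mathcal LC$ commutes, by (T2). Now $\mathcal LP\to\mathcal LP_{\mathbb Q}$ is a fibrewise rationalization [14], and $\mathcal LP_{\mathbb Q}\to\mathcal LC$ has a section. So the universal pair commutes. Thus for every $S$, every map $(S^1\vee S^1)\times S\to C$ extends over $S^1\times S^1\times S$.

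The fibration $Q=C^2\to C$ has the same extension property. We show that it is a fibrewise infinite loop space, which implies that $C$ is Mal'tsev. For the rest of the proof everything is over $C$, and a *module* is a parametrized $H\mathbb Q$-module.

Let $V$ be a module whose fibre has finite-dimensional homotopy, concentrated in positive degrees. The power maps $x\mapsto x^j$ identify the fibrewise rational chains of $\Omega^\infty V$ with $\prod_{j\ge0}\operatorname{Sym}^jV$, by the calculation of the rational cohomology of Eilenberg–Mac Lane spaces. So if $L$ is a module that is bounded above, every map $\Omega^\infty V\to\Omega^\infty L$ has a unique finite expansion $\sum\lambda_j(x^j)$, with $\lambda_j\in[\operatorname{Sym}^jV,L]$. Pointed maps correspond to expansions without constant term.

Suppose inductively that the Postnikov section $Q_{k-1}$ is $\Omega^\infty V$, where $V$ has homotopy in degrees $2,\dots,k-1$. Then $Q_k$ is the fibre of a pointed map $\kappa:\Omega^\infty V\to\Omega^\infty L$, where $L$ is concentrated in degree $k+1$. Write
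$$\kappa(x)=\lambda_1(x)+\sum_{j\geq r}\lambda_j(x^j),\qquad r\geq2.$$
We claim that $\lambda_r=\lambda_1\zeta$ for some $\zeta:\operatorname{Sym}^rV\to V$.

Let $U=\Omega^\infty(V\oplus\Omega V\oplus\Omega V)$, with coordinates $x,a,b$, and let $S$ be its $(k-1)$-skeleton. Let $\xi,\eta$ be the standard basis of $H^1(S^1\times S^1)$. The map $x+\xi a+\eta b$ from $(S^1\vee S^1)\times S$ to $Q_{k-1}$ lifts to $Q$, since its source has dimension at most $k$. Extend the lift over $S^1\times S^1\times S$ and project back to $Q_{k-1}$. The result has the form
$$x+\xi a+\eta b+\xi\eta z,\qquad z:S\to\Omega^\infty\Omega^2V,$$
and $\kappa$ vanishes on it. For dimensional reasons $z$ extends over $U$, and restriction from $U$ to $S$ is injective on cohomology in degree $k-1$. Taking the coefficient of $\xi\eta$, we obtain on $U$ the relation
$$\lambda_1(z)+\sum_{j\geq r}\Big(j\,\lambda_j(x^{j-1}z)\pm j(j-1)\,\lambda_j(x^{j-2}ab)\Big)=0.$$
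Expand in $x,a,b$, and let $z'$ be the part of $z$ of tridegree $(r-2,1,1)$. In that tridegree the relation reads
$$\lambda_1(z')\pm r(r-1)\lambda_r(x^{r-2}ab)=0.$$
So the composite of $\lambda_r$ with the multiplication $\operatorname{Sym}^{r-2}V\otimes V\otimes V\to\operatorname{Sym}^rV$ factors through $\lambda_1$. The multiplication has a section, and the claim follows.

The map $x\mapsto x-\zeta(x^r)$ is the identity on homotopy groups of fibres, so it is a pointed equivalence. Precomposing $\kappa$ with it replaces $r$ by $r+1$. Since $\lambda_j=0$ when $2j>k+1$, finitely many steps make $\kappa$ linear. Then $Q_k$ is $\Omega^\infty$ of the fibre of $\lambda_1$, which completes the induction. □

The next lemma leaves a gap between solutions in a group and solutions in its rationalization. The gap absorbs the denominators introduced by self-maps of $P$.

**Lemma 6.3.** *Let $\Gamma$ be a finitely generated nilpotent group whose rationalization $\Gamma_{\mathbb Q}$ is not abelian. There are a number field $\mathbb K$ and a finite set of constants in $\Gamma$ with the following properties.*

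(a) *An instance $f$ of $\operatorname{H10}(\mathbb K)$ can be converted in polynomial time into a system $\Sigma_f$ of group equations with these constants. If $f$ is solvable, then $\Sigma_f$ is solvable in $\Gamma$. If $\Sigma_f$ is solvable in $\Gamma_{\mathbb Q}$, then $f$ is solvable.*

(b) *Some system with these constants is solvable in the profinite completion $\hat\Gamma$ but not in $\Gamma_{\mathbb Q}$.*

*If $\Gamma_{\mathbb Q}$ has class two and its commutator form is the determinant $\mathbb K_0^2\times\mathbb K_0^2\to\mathbb K_0$ over a number field $\mathbb K_0$, then we can take $\mathbb K=\mathbb K_0$.*

*Proof.* Let $t$ be the order of the torsion subgroup. Replacing each equation $w=1$ by $w^t=1$ reduces us to the case in which $\Gamma$ is torsion-free. Let $n\ge2$ be its class, and choose constants $g_i$ such that the iterated commutator $\beta(x,y)=[x,y,g_3,\dots,g_n]$ is not always trivial. It induces a non-degenerate alternating form $\beta:V\times V\to W$ of free abelian groups of finite rank. Here $V$ is a quotient of $\Gamma$, and $W$ is the central subgroup generated by the values.

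Let $\Lambda$ be $\mathbb Z$, $\mathbb Q$ or $\hat{\mathbb Z}$. A linear relation among values of $\beta$, with unknown and constant arguments, can be written as a group equation. A system of such relations is solvable in $V\otimes\Lambda$ if and only if the group equations are solvable in $\Gamma$, $\Gamma_{\mathbb Q}$ or $\hat\Gamma$ respectively.

Let $A$ be the ring of endomorphisms $\alpha$ of $V$ for which there is an endomorphism $\alpha_W$ of $W$ with
$$\beta(\alpha u,v)=\beta(u,\alpha v)=\alpha_W\beta(u,v).$$
Computing $\beta(\alpha u,\alpha'v)$ in two ways shows that $A$ is commutative. Fix a basis $v_i$ of $V$, and represent $\alpha$ by the unknowns $x_i=\alpha v_i$. Membership in $A$ is expressed by the relations
$$\beta(x_i,v_j)=\beta(v_i,x_j),\qquad \sum n_{ij}\beta(x_i,v_j)=0,$$
where $(n_{ij})$ runs through a basis of the relations among the $\beta(v_i,v_j)$. These conditions are linear in the $x_i$, so by flatness they define $A\otimes\Lambda$ over each $\Lambda$. By non-degeneracy, the relations
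$$\beta(x_i,v_j)+\beta(x_i',v_j)=\beta(x_i'',v_j),\qquad \beta(x_i,x_j')=\beta(x_i'',v_j)$$
express $\alpha+\alpha'=\alpha''$ and $\alpha\alpha'=\alpha''$ respectively.

Let $\mathbb K$ be a residue field of $A\otimes\mathbb Q$. The image of $A$ in $\mathbb K$ is an order $O=A/(a_1,\dots,a_r)$. An equation $f=0$ over $O$ becomes the equation $f=\sum a_iy_i$ over $A$, with new unknowns $y_i$. We have now translated polynomial systems over $O\otimes\Lambda$ into group equations, by one rule for all three $\Lambda$.

Choose primes $a,b\equiv1\pmod 8$ that are unramified in $\mathbb K$, with $b\equiv1\pmod a$. The classical polynomial
$$q(u)=(u^2-a)(u^2-b)(u^2-ab)$$
has no root in $\mathbb K$. It has a root in $\hat{\mathbb Z}$, by quadratic reciprocity and Hensel's lemma. The equation $q(u)=0$ proves (b).

For (a), homogenize $f$ with a new unknown $z$, and add the equation $zw=q(u)$. A solution in $\mathbb K$ has $z\neq0$, so it gives a solution of $f$. Conversely, given a solution of $f$, take for $z$ a positive integer that multiplies it into $O$, and for $u$ a root of $q$ modulo $z$. This gives a solution in $O$. Only finitely many shapes of equation occur, so the translation takes polynomial time and uses finitely many constants.

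In the situation of the last sentence of the lemma, $A\otimes\mathbb Q$ contains $\mathbb K_0$, is commutative, and acts faithfully on $W\otimes\mathbb Q=\mathbb K_0$. So it equals $\mathbb K_0$. □

**Proposition 6.4.** *Let $S$ be a finite complex with a lift $s:S\to P$ such that $\Gamma_0=\pi_1(\operatorname{Map}_Y(S,C),\rho s)$ is not abelian. Then the Hasse principle fails in dimension $d$, and $\operatorname{H10}(\mathbb K)$ reduces to $\operatorname{Lift}(p,d)$. Here $\mathbb K$ is given by Lemma 6.3 for a group with rationalization $\Gamma_0$.*

*Proof.* We may assume that $S\to Y$ is simplicial. The Postnikov tower of $P$ gives a finite tower of principal fibrations of mapping spaces. The homotopy groups of its layers are the groups $H^{k-i}(S;\pi_kF)$ with local coefficients. By induction, $\Gamma'=\pi_1(\operatorname{Map}_Y(S,P),es)$ is finitely generated and nilpotent, with rationalization $\pi_1(\operatorname{Map}_Y(S,P_{\mathbb Q}),\iota\rho s)$. Since $\rho\iota$ is an equivalence, $\iota$ embeds $\Gamma_0$ as a retract of this rationalization. Let $\Gamma\subset\Gamma'$ be the preimage of $\iota_*\Gamma_0$. Then $\Gamma_{\mathbb Q}=\Gamma_0$.

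Apply Lemma 6.3 to $\Gamma$. Let $J_0$ be a wedge of circles, one for each constant. Let $\gamma:J_0\times S\to P$ represent the constants, and let $\gamma_0:J_0\times S\to C$ represent their images in $\Gamma_0$. Then $\gamma\simeq\iota\gamma_0$ as maps to $P_{\mathbb Q}$. By Lemma 2.2, $\gamma$ extends to a $d$-connected map $L\to P$ from a finite complex $L$.

Given a system $\Sigma$, form $J$ from $J_0$ by adding a circle for each unknown and a disc for each equation. Put
$$B_\Sigma=L\cup_{J_0\times S}(J\times S),$$
where $J\times S$ maps to $Y$ through $S$. With product triangulations, this complex and its simplicial map to $Y$ are built in polynomial time.

If $\Sigma$ is solvable in $\Gamma$, then $\gamma$ extends over $J\times S$, so $B_\Sigma$ lifts to $P$. Conversely, suppose that $B_\Sigma$ lifts to $P$. By (T2), the lift on $L$ comes from a self-map $\phi$ of $P$, so $\phi\gamma$ extends over $J\times S$. The map $\theta=\rho\phi_{\mathbb Q}\iota$ is an equivalence, and $\theta^{-1}\rho\phi\gamma\simeq\gamma_0$. Hence $\gamma_0$ extends over $J\times S$, and $\Sigma$ is solvable in $\Gamma_0$. Thus $f\mapsto B_{\Sigma_f}$ is the required reduction.

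Finally, take $\Sigma$ from Lemma 6.3(b). Then $B_\Sigma$ does not lift to $P$. But $\Sigma$ is solvable in each finite group $\pi_1\operatorname{Map}_Y(S,Z_j)$. So $B_\Sigma$ lifts to every $Z_j$, and hence to $\hat P$ by (C1). □

## 7. Hardness in the Absence of an Obstruction Theory

The Hasse principle lets us work with $\hat P$, where compactness reduces matters to a statement about finite rings.

**Lemma 7.1.** *Let $R$ be a finite ring. For $k\geq1$, let $\mathcal O_k\subset R^k$ contain zero and the standard basis vectors. Suppose that $\sum a_iv_i\in\mathcal O_n$ whenever $(a_1,\dots,a_k)\in\mathcal O_k$ and $v_1,\dots,v_k\in\mathcal O_n$. If $(1,1)\notin\mathcal O_2$, there is a subset of $R$ that contains exactly one entry of each triple in $\mathcal O_3$ with sum $1$.*

*Proof.* The set $\mathcal O_1$ is closed under products and contains the entries of all tuples in the $\mathcal O_k$. Among the idempotents $\varepsilon\in\mathcal O_1$ with $(\varepsilon,\varepsilon)\notin\mathcal O_2$, choose one for which the ring $R'=\varepsilon R\varepsilon$ is smallest. Our subset consists of those $a$ for which $\varepsilon a\varepsilon$ is a unit of $R'$.

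Let $(a_1,a_2,a_3)\in\mathcal O_3$ have sum $1$, and put $b_i=\varepsilon a_i\varepsilon$. Then $(b_1,b_2,b_3)\in\mathcal O_3$ has sum $\varepsilon$. Suppose that two entries, say $b_1$ and $b_2$, are units. Their inverses are positive powers, so
$$(\varepsilon,\varepsilon)=b_1(b_1^{-1},0)+b_2(0,b_2^{-1})+b_3(0,0)$$
lies in $\mathcal O_2$. This is a contradiction.

Suppose instead that no $b_i$ is a unit. Since $R'$ is finite, no non-empty product of them is a unit. For a word $w$ in the $b_i$, write $[w]\in R'$ for its value. Call $w$ *terminal* if it has a proper prefix with the same value. Every word of length $|R'|$ has a terminal prefix, so the minimal terminal words are the leaves of a finite full ternary tree. By induction on the tree, their values form a tuple in some $\mathcal O_k$ with sum $\varepsilon$.

Write a leaf as $w=w'v$, with $[w]=[w']$ and $v$ non-empty. Then $[w][v]=[w]$. Let $\varepsilon_w$ be the idempotent power of $[v]$. We have $[w]\varepsilon_w=[w]$ and $\varepsilon_w\neq\varepsilon$, so $(\varepsilon_w,\varepsilon_w)\in\mathcal O_2$ by minimality. Therefore
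$$(\varepsilon,\varepsilon)=\sum_w[w]\,(\varepsilon_w,\varepsilon_w)\in\mathcal O_2,$$
which is again a contradiction. □

**Proposition 7.2.** *If $p$ satisfies the Hasse principle but has no obstruction theory in dimension $d$, then $\operatorname{Lift}(p,d)$ is NP-hard.*

*Proof.* By (C1) and (C2), the set $[\hat P^k,\hat P]=\lim\,[\hat P^k,Z_j]$ is profinite. The coefficients of a map depend continuously on it, so they form a compact subset of $\operatorname{End}(\hat\pi)^k$. For $k=1$ we get a compact topological monoid $M$. Choose an idempotent $e$ in its minimal ideal, so that $eMe$ is a group.

Realize $e$ by a self-map of $\hat P$, and let $D$ be its telescope. The map $\hat P\to D$ induces the projection $\hat\pi\to e\hat\pi$. The classes in $[\hat P,\hat P]$ with coefficient $e$ form a non-empty compact set, on which precomposition with our self-map is continuous. The resulting inverse limit is non-empty, so there is a map $D\to\hat P$ inducing the inclusion of $e\hat\pi$. It follows that every self-map of $D$ is an equivalence, and that the coefficients of maps $D^k\to D$ form a compact set.

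Let $\mathcal O_k$ be the set of $(a_1,\dots,a_k)$ such that some map $D^{k+1}\to D$ has coefficients $(1-\sum a_i,a_1,\dots,a_k)$. Projections and composition give the closure properties of Lemma 7.1. If $(1,1)$ were in $\mathcal O_2$, then $D$ would be Mal'tsev by Lemma 3.2, and we would get maps $T(P)\to D\to\hat P$. The Hasse principle and (T2) would then give a map $T(P)\to P$, contrary to Proposition 3.4.

By compactness, there is an $m$ such that $(1,1)$ is not in the image of $\mathcal O_2$ over the finite ring $R=\operatorname{End}(e\hat\pi/m)$. Call an endomorphism of $e\hat\pi$ *marked* if its image lies in the subset of $R$ given by Lemma 7.1.

We reduce from one-in-three satisfiability, which is NP-complete [20]. An instance is a set of triples of distinct variables, and one asks for an assignment making exactly one variable true in each triple. Let $\delta_i:P^2\to P^3$ send $(x,y)$ to the triple with $x$ in position $i$ and $y$ elsewhere. By Lemma 2.2, choose a $d$-connected map $L_2\to P^2$ from a finite complex. Extend
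$$(\delta_1,\delta_2,\delta_3):L_2\sqcup L_2\sqcup L_2\to P^3$$
to a $d$-connected map $L_3\to P^3$ in the same way. Form $B$ from a copy of $L_2$ for each variable and a copy of $L_3$ for each triple, by identifying the three copies of $L_2$ in $L_3$ with those of its variables.

A satisfying assignment gives a lift of $B$ to $P$. Use the first projection of $P^2$ for true variables and the second for false ones. For each triple, use the projection of $P^3$ to the true position.

Conversely, suppose that $B$ lifts. By (T2), we get a map $P^2\to P$ for each variable and a map $P^3\to P$ for each triple, compatible under the $\delta_i$. Complete them and compose with $D\to\hat P$ and $\hat P\to D$ to obtain operations on $D$. Let $(a_v,b_v)$ be the coefficients for the variable $v$. The sum $u_v=a_v+b_v$ is induced by a self-map of $D$, hence by an equivalence.

The operation for a triple $(v_1,v_2,v_3)$ has coefficients $(a_{v_1},a_{v_2},a_{v_3})$, and their sum equals each $u_{v_i}$. So the elements $u_{v_i}^{-1}a_{v_i}$ form a triple in $\mathcal O_3$ with sum $1$. Declare $v$ true when $u_v^{-1}a_v$ is marked. This is a satisfying assignment. □

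## 8. Classification of Lifting Problems

Recall that $p$ is any fibration over a finite connected complex whose fibre is simply connected and of finite type, and that $P$ is its fibrewise $(d-1)$st Postnikov section.

**Theorem 8.1.** *The fibration $p$ has an obstruction theory in dimension $d$ if and only if some self-map of $P$ factors through a principal fibration. Moreover, the following are equivalent:*

(a) *$p$ satisfies the Hasse principle in dimension $d$;*

(b) *some self-map of $P$, followed by $P\to P_{\mathbb Q}$, factors through a principal fibration;*

(c) *the rational core of $P$ is a retract of a principal fibration.*

*Proof.* The first statement is Proposition 3.4. If (a) holds, then $C$ is Mal'tsev by Propositions 6.2 and 6.4, so it is a retract of $T(C)$. This is (c). Since $e_{\mathbb Q}\simeq\iota\rho$ in Lemma 6.1, (c) implies (b). Proposition 5.3 shows that (b) implies (a). □

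**Theorem 8.2.** *For each $p$ and $d$, exactly one of the following holds.*

1. *There is an obstruction theory, the Hasse principle holds, and $\operatorname{Lift}(p,d)$ is solvable in polynomial time.*
2. *There is no obstruction theory, the Hasse principle holds, and $\operatorname{Lift}(p,d)$ is NP-complete.*
3. *The Hasse principle fails, and $\operatorname{H10}(\mathbb K)$ reduces to $\operatorname{Lift}(p,d)$ for some number field $\mathbb K$.*

*Proof.* By Theorem 8.1, an obstruction theory implies the Hasse principle, and the Hasse principle implies (R). The first case is now Corollary 4.2, and the second follows from Propositions 5.3 and 7.2. If the Hasse principle fails, then $C$ is not Mal'tsev, and Propositions 6.2 and 6.4 apply. □

*Remark* 8.3. The equations $x^2=x$ and $x+y+z=1$ express one-in-three satisfiability, so $\operatorname{H10}(\mathbb K)$ is NP-hard. Unless $\mathrm P=\mathrm{NP}$, a lifting problem is therefore solvable in polynomial time if and only if it has an obstruction theory.

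## 9. Applications

The following lemma identifies the number field in our examples.

**Lemma 9.1.** *Let $n$ be even and $d\geq2n$. Suppose that $\pi\otimes\mathbb Q$ consists of one copy of a number field $\mathbb K$ in each of the degrees $n$ and $2n-1$, with Whitehead product a non-zero rational multiple of the multiplication. If every self-map of $P$ is a rational equivalence on fibres, then the Hasse principle fails and $\operatorname{H10}(\mathbb K)$ reduces to $\operatorname{Lift}(p,d)$.*

*Proof.* We can take $C=P_{\mathbb Q}$ and $e=\mathrm{id}$. Map $S=S^{n-1}\times S^{n-1}$ to a point of $P$. Then $\Gamma_0$ is the group of homotopy classes of maps from $S$ to the loop space of the fibre of $P_{\mathbb Q}$. It is a central extension of $\mathbb K^2$ by $\mathbb K$. Classes pulled back from the same factor of $S$ commute. The commutator of classes from different factors is their Samelson product. So the commutator form is a multiple of the determinant, and we apply Proposition 6.4 and the last statement of Lemma 6.3. □

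### 9.1. Every Number Field Occurs

The third case of Theorem 8.2 cannot be strengthened without solving a problem in number theory.

**Theorem 9.2.** *For every number field $\mathbb K$ there is a fibration $p$ over $\Sigma\mathbb RP^2$ that violates the Hasse principle in dimension $4$, such that $\operatorname{Lift}(p,4)$ and $\operatorname{H10}(\mathbb K)$ reduce to each other.*

*Proof.* Let $O$ be the ring of integers of $\mathbb K$, and let $E_0$ be the fibre of the cup square $K(O,2)\to K(O,4)$. Put $Y=\Sigma\mathbb RP^2$, and let $w\in H^2(Y;O/2)\cong O/2$ correspond to $1$. Let $p$ be the pullback along $w$ of $E_0\to K(O,2)\to K(O/2,2)$.

The fibre has $\pi_2=2O$ and $\pi_3=O$, with Whitehead product $\pm2xy$. Suppose that a self-map induces $\alpha$ and $\alpha'$ on the rationalizations of these groups. Then $\alpha(x)\alpha(y)=\alpha'(xy)$. The self-map fixes the first obstruction to a section, which is the class of $2$ in $H^3(Y;2O)=2O/4O$. So $\alpha(1)\neq0$, and $\alpha/\alpha(1)$ is a ring endomorphism of $\mathbb K$. Hence $\alpha$ and $\alpha'$ are bijective, and Lemma 9.1 applies.

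For the opposite reduction, $g$ lifts exactly when some $x\in H^2(B;O)$ satisfies $x^2=0$ and reduces to $g^*w$. Multiplying $x$ by an odd integer preserves both conditions. We may therefore replace $O$ by $O\otimes\mathbb Z_{(2)}$. In terms of simplicial cochains, with $\tilde w$ an integral lift of a cocycle for $g^*w$, the conditions are
$$\delta x=0,\qquad x=\tilde w+2y+\delta u,\qquad x\cup x=\delta v.$$
The ring $O\otimes\mathbb Z_{(2)}$ is a finite intersection of valuation rings of $\mathbb K$, and each of these is a Diophantine subset of $\mathbb K$ [21, Ch. 4]. So this system can be converted into an instance of $\operatorname{H10}(\mathbb K)$. □

### 9.2. Sphere Bundles

The next result covers nowhere-zero sections of vector bundles, and equivariant maps from free complexes to representation spheres of finite groups.

**Corollary 9.3.** *Let $F\simeq S^n$. If $n$ is odd, then the Hasse principle holds and $\operatorname{Lift}(p,d)$ is in NP. If $n$ is even and $d\geq2n$, then either every instance has a lift, or the Hasse principle fails and $\operatorname{H10}(\mathbb Q)$ reduces to $\operatorname{Lift}(p,d)$.*

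*Proof.* For odd $n$, the fibre of $P_{\mathbb Q}$ has at most one non-zero homotopy group. So $P_{\mathbb Q}$ is principal, and (R) holds.

Let $n$ be even. Suppose that a self-map of $P$ has degree zero on the fibre. It is then null on the fibre, by (T2), so its telescope is equivalent to $Y$. Since $Y$ is finite, a section of the telescope factors through $P$, and every instance has a lift. If there is no such self-map, Lemma 9.1 applies with $\mathbb K=\mathbb Q$. □

### 9.3. The Borsuk–Ulam Problem

The *index* of a complex $X$ with a free involution is the least $n$ for which there is an equivariant map from $X$ to the antipodal sphere $S^n$.

**Theorem 9.4.** *Fix $n,d\geq2$. Consider the problem of deciding whether a finite simplicial complex of dimension at most $d$ with a free simplicial involution has index at most $n$.*

(a) *If $d<2n$, or if $n$ is $3$ or $7$, it is solvable in polynomial time.*

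(b) *If $d\geq2n$ and $n$ is odd and different from $3$ and $7$, it is NP-complete.*

(c) *If $d\geq2n$ and $n$ is even, then $\operatorname{H10}(\mathbb Q)$ reduces to it.*

The case $d<2n$ is due to [7], and decidability for odd $n$ is due to [26].

*Proof.* Let $p$ be $S^d\times_{\mathbb Z/2}S^n\to\mathbb RP^d$. Triangulate $S^d$ as the boundary of a cross-polytope. Given $X$, send the barycentres of each orbit of $i$-simplices to the $i$th pair of opposite vertices. This is an equivariant simplicial map on the barycentric subdivision. After two more subdivisions of source and target, it induces a simplicial map of the quotients, whose lifts are the equivariant maps $X\to S^n$. Conversely, a simplicial map to $\mathbb RP^d$ determines a double cover. So our problem is equivalent to $\operatorname{Lift}(p,d)$.

If $d<2n$, Remark 3.5 gives an obstruction theory. For $n=3$ or $7$, the operation $x(y^{-1}z)$ on unit quaternions or octonions is equivariant and has coefficients $(1,-1,1)$. So $P$ is Mal'tsev, and again there is an obstruction theory. This proves (a).

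For (b), Corollary 9.3 gives the Hasse principle, so it suffices to exclude a map $T(P)\to P$. Such a map restricts to a self-map of $P$, of degree $k$ on the fibre, say. The self-map preserves the mod $2$ Euler class, which is the generator of $H^{n+1}(\mathbb RP^d;\mathbb F_2)$. Hence $k$ is odd. On fibres the self-map factors through a loop space, so $k^2$ annihilates the Whitehead square in $\pi_{2n-1}S^n$. By Adams's theorem [1], that element has order two, which is a contradiction.

For (c), the Borsuk–Ulam theorem shows that the identity of $\mathbb RP^d$ does not lift. Apply Corollary 9.3. □

The theorem of [19] states that no algorithm decides whether a polynomial with integer coefficients has a rational zero. Granting it, we obtain the following.

**Corollary 9.5.** *No algorithm decides whether a finite $4$-dimensional complex with a free involution maps equivariantly to $S^2$. In particular, the index is not computable.*

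Thus the uncertainty of one in the algorithm of [26] cannot be removed.
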